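\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ii}{\mathrm{i}}
\numberwithin{equation}{section}

\begin{document}

\title{Estimation of Unitarily Invariant Norms with a Limited Number of Matrix--Vector Products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Large matrices in statistics and scientific computing are often available only through matrix--vector products. Unitarily invariant norms summarize the spectrum of such a matrix. They include the nuclear norm and the variance explained by the leading principal components. In this article, we determine, for every unitarily invariant norm, the best approximation factor attainable with $K$ adaptive products. The answer is sharp up to logarithmic factors once $K$ exceeds a polylogarithmic threshold, and it is given by an explicit extremal problem for vectors with dominated even moments. A two-stage estimator attains it. For the matching lower bound, we show that a Cauchy random matrix of order $O(K^2)$ hides all but logarithmically many moments of the remaining spectrum. As applications, we obtain the optimal exponents for all Schatten and Ky Fan norms. In particular, up to logarithmic factors, the sum of the $k$ largest singular values takes $k^{1/2}$ products to estimate, whereas the variance explained by $k$ principal components in high dimension takes $k^{1/3}$.
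\end{abstract}

\section{Introduction}

Hessians, solution operators and large covariance matrices are often much easier to apply to a vector than to write down. The natural cost of a procedure for such a matrix is the number of matrix--vector products that it uses \citep{Sun2019}. This cost is well understood for the trace of a positive semidefinite matrix, for which a number of products independent of the dimension suffices \citep{Avron2011,Meyer2021}.

Many spectral summaries, however, are not traces of low-degree polynomials. One example is the Ky Fan $k$-norm, the sum of the $k$ largest singular values. For a covariance matrix it is the variance explained by $k$ principal components. For an $n\times n$ matrix and $k=n$, it is the nuclear norm. More generally, one may wish to estimate any norm that depends only on the singular values.

Several estimators have been proposed. \citet{Musco2018} combined stochastic trace estimation, ridge regression and deflation to build an approximate histogram of the singular values, and applied it to Schatten, Orlicz and Ky Fan norms. \citet{Bhattacharjee2025} combined deflation with spectral density estimation, and estimated the nuclear norm of a symmetric matrix with about $n^{1/2}$ products.

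Lower bounds are harder to obtain, because each query may depend on all earlier answers. \citet{Simchowitz2018} treated leading eigenvectors, and \citet{Braverman2020} used the conditional structure of Wishart matrices to treat the smallest eigenvalue. \citet{Chewi2023} gave a general reduction in which $K$ adaptive queries are simulated by a block Krylov space with about $K^2$ vectors; see also \citet{Bakshi2023}. A hard instance for this reduction has to withstand $K^2$ products, which is costly when the instance must also have a small norm. In the different model of data streams, \citet{Blasiok2017} characterized the cost of all symmetric vector norms, and \citet{Li2016} found that even Schatten norms of sparse matrices are easier than the others. We are not aware of a characterization for matrix--vector products, or of a published sharp trade-off between the number of products and the approximation factor for the Ky Fan norms.

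In this article, we give such a characterization for all unitarily invariant norms. Let $\sigma_K$ be the $K$th largest singular value. Roughly speaking, $K$ products reveal the histogram of the singular values above $\sigma_K/K$, together with the even moments of those below this level. We prove that no adaptive method improves on the resulting worst-case approximation factor by more than logarithmic terms.

The main step is the lower bound. We take the direct sum of a Cauchy random matrix and a diagonal matrix, and rotate it at random. A matrix integral of the type studied by \citet{Hua1963} gives the exact likelihood of an adaptive sequence of queries. We show that this likelihood is a bounded holomorphic function of any one diagonal entry. The entries can then be exchanged one at a time between two distributions with equal moments. Moment matching is a familiar device in functional estimation \citep{Lepski1999,Cai2011}; here it applies to adaptive products without any reduction to Krylov methods.

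\section{Preliminaries on Unitarily Invariant Norms and the Matrix--Vector Model}

This section fixes the notation and records the known results that we use. Throughout, $c$ and $C$ are positive absolute constants whose values may change, and $n$ is larger than an absolute constant.

\subsection{Unitarily Invariant Norms}

Let $N$ be a norm on $\R^n$ that is invariant under permutations and sign changes. For $A\in\R^{n\times n}$ with singular values $\sigma_1\ge\dots\ge\sigma_n$, write $N(A)=N(\sigma)$. These are exactly the unitarily invariant norms. Shorter vectors are padded with zeros. We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|_{\op}$, $\|\cdot\|_F$, $\|\cdot\|_*$ for the operator, Frobenius and nuclear norms.

Let $F_k(x)$ be the sum of the $k$ largest values of $|x_i|$. Fan's dominance theorem states that if $F_k(x)\le F_k(y)$ for all $k$, then $N(x)\le N(y)$ \citep[Chapter IV]{Bhatia1997}. Let $\varphi(k)$ be the norm of a vector of $k$ ones. By dominance, $\varphi(k)$ is nondecreasing and $\varphi(k)/k$ is nonincreasing.

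The quantity $F_k(\sigma)/k$ is an upper expected shortfall of the singular values. With $m(u)=\#\{i:\sigma_i>u\}$, the threshold representation of \citet{Rockafellar2000} reads
\begin{equation}\label{eq:layer}
F_k(\sigma)=\min_{\tau\ge0}\Big\{k\tau+\sum_i(\sigma_i-\tau)_+\Big\}=\int_0^\infty\min\{k,m(u)\}\,du .
\end{equation}
Thus, tail sums can be recovered from counts without locating $\sigma_k$.

\subsection{The Matrix--Vector Model}

A query chooses $v\in\R^n$ and receives either $Av$ or $A^\top v$. Algorithms are measurable, may be randomized and adaptive, and use exact arithmetic. Only queries are counted. Let $\alpha_K(N)$ be the infimum of all $\alpha\ge1$ for which some algorithm with at most $K$ queries returns $\hat N$ such that
\[
\Pr\{N(A)\le\hat N\le\alpha N(A)\}\ge 2/3\qquad\text{for every }A\in\R^{n\times n}.
\]
Define $\alpha_K^+(N)$ in the same way for positive semidefinite inputs.

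\begin{lemma}[Known results]\label{lem:known}
Let $S$ be an $n\times n$ positive semidefinite matrix with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$.
\begin{itemize}
\item[(a)] For $2\le K\le n/2$, $O(K\log n)$ products with $S$ yield an orthogonal projector $\Pi$ of rank at most $2K$ such that $\|(I-\Pi)S\|_{\op}\le200\lambda_{K+1}$ with probability at least $0.99$.
\item[(b)] For $\epsilon,\delta\in(0,1/2)$, $O\{\epsilon^{-2}\log(1/\delta)\}$ products with $S$ yield an estimate of $\tr S$ with relative error at most $\epsilon$, with probability at least $1-\delta$.
\end{itemize}
\end{lemma}

Part (a) follows from Corollary 10.10 of \citet{Halko2011}, with oversampling $K$ and $O(\log n)$ power iterations, and Markov's inequality. Part (b) is the bound for the Gaussian trace estimator in \citet{Avron2011}.

\section{The Proposed Method}

\subsection{The Even-Moment Modulus}

For $1\le K\le n$, define
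\begin{equation}\label{eq:modulus}
\Delta_K(N)=1\vee\sup\left\{\frac{N(x)}{N(y)+K\varphi(K)}:\ x,y\in[0,1]^n,\ \|x\|_{2j}\le\|y\|_{2j}\text{ for }j=1,2,\dots\right\}.
\end{equation}
The vectors $x$ and $y$ represent two candidates for the part of the spectrum below a threshold, which is normalized to one. The term $K\varphi(K)$ is the norm of $K$ singular values of size $K$. It will be the cost, up to logarithmic factors, of preventing an algorithm from resolving the spectrum below the threshold. For positive semidefinite matrices, the corresponding quantity is
\[
\Delta^+_K(N)=1\vee\sup\left\{\frac{N(x)}{N(y)+K^2\varphi(K)}:\ x,y\in[0,1]^n,\ \|x\|_{j}\le\|y\|_{j}\text{ for }j=1,2,\dots\right\}.
\]

\subsection{Estimation Procedure}\label{sec:proc}

Fix $2\le K\le n/2$ and $0<\epsilon\le1/10$, and let $q=\lceil\log_2n\rceil$. The procedure uses only products with $S=A^\top A$. We assume $A\ne0$, since one Gaussian query decides this almost surely.

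The first stage chooses a threshold. Compute $\Pi$ from Lemma~\ref{lem:known}(a), and let $\gamma=\|A(I-\Pi)\|_{\op}$. Every positive semidefinite $W$ satisfies $\|W\|_{\op}\le(\tr W^q)^{1/q}\le2\|W\|_{\op}$. Applying Lemma~\ref{lem:known}(b) to the $q$th powers of $(I-\Pi)S(I-\Pi)$ and $S$ therefore gives $\hat\gamma\in[\gamma,2\gamma]$ and $\hat\sigma_1\in[\sigma_1,2\sigma_1]$. Set
\[
g=\max(\hat\gamma,\hat\sigma_1/n),\qquad \tau=\epsilon g/K .
\]
For each $u\ge\tau$, Lemma~\ref{lem:ridge} in the Appendix constructs a symmetric operator $X_u\preceq I$ with
\begin{equation}\label{eq:Xu}
S(S+u^2I)^{-1}\preceq X_u\preceq S(S+u^2I)^{-1}+\epsilon n^{-2}I .
\end{equation}

The second stage estimates tail sums above $\tau$ and moments below $\tau$. Let $h(x)=\Pr\{\mathrm{Binomial}(d,x)>d/2\}$. By Hoeffding's inequality, for some $d=O\{\epsilon^{-2}\log(n/\epsilon)\}$ this polynomial is at most $\epsilon/n$ on $[0,1/2-\epsilon/8]$ and at least $1-\epsilon$ on $[1/2+\epsilon/8,1]$. Let $u_l=\tau(1+\epsilon)^l$ for $l\ge0$, and let $\bar u$ be the first of these points with $\bar u\ge\hat\sigma_1$. On each interval $[u_l,u_{l+1})$ below $\bar u$, let $\hat m(u)$ be an estimate of $\tr h(X_{u_l})$ with relative error $\epsilon$. In view of \eqref{eq:layer}, define
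\begin{equation}\label{eq:shat}
\hat F_k=\int_\tau^{\bar u}\min\{k,\hat m(u)\}\,du,\qquad \hat s_k=\hat F_k-\hat F_{k-1},\qquad k=1,\dots,n,
\end{equation}
with $\hat F_0=0$. The vector $\hat s$ is nonnegative and nonincreasing. Next, for $j\le q$, obtain $\hat a_j$ between $(\tr X_\tau^j)^{1/(2j)}$ and twice that value, and put
\begin{equation}\label{eq:That}
\hat T=\max\{N(x):x\in[0,1]^n,\ \|x\|_{2j}\le\hat a_j\text{ for }j=1,\dots,q\}.
\end{equation}
All trace estimates are run so that their total failure probability is at most $0.01$. In summary:
\begin{itemize}
\setlength{\itemindent}{0.3in}
\item[Step 1:] Compute $\Pi$ and the threshold $\tau$.
\item[Step 2:] Compute $\hat s$ from \eqref{eq:shat} and $\hat T$ from \eqref{eq:That}.
\item[Step 3:] Return $\hat N=2N(\hat s)+3\tau\hat T$.
\end{itemize}

\begin{remark}
The construction of $\hat s$ follows the histogram method of \citet{Musco2018}. The term $\hat T$ is needed when the budget is too small to resolve the whole relevant spectrum. Since $\Pi$ is used only to choose $\tau$ and to precondition, constant-factor accuracy is enough in the first stage. The queries do not depend on $N$.
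\end{remark}

\section{Theoretical Properties}

We first bound the error of the estimator, and then show that it cannot be improved.

\begin{theorem}[Accuracy of $\hat N$]\label{thm:upper}
The procedure uses $O\{K\epsilon^{-6}\log^4(n/\epsilon)\}$ products with $S$. With probability at least $0.98$, the following hold for all norms $N$ simultaneously:
\begin{itemize}
\item[(a)] $N(A)\le\hat N\le70\,\Delta_K(N)N(A)$;
\item[(b)] if $K\varphi(K)\ge\varphi(n)$, then $|N(\hat s)-N(A)|\le63\,\epsilon N(A)$.
\end{itemize}
\end{theorem}

A \emph{Cauchy matrix of order $r$} is a random real symmetric $r\times r$ matrix $M$ with density proportional to $\det(I+M^2)^{-(r+1)/2}$. For a probability measure $\mu$ on $[-1,1]$ and $n>r$, consider
\begin{equation}\label{eq:hard}
H=U\{M\oplus\operatorname{diag}(b_1,\dots,b_{n-r})\}U^\top ,
\end{equation}
where $U$ is Haar orthogonal, each $b_i$ has law $\mu$, and all of these variables are independent.

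\begin{theorem}[Indistinguishability of spectra with equal moments]\label{thm:hide}
Let $L\ge2$ be even and let $r=10^5L^2<n$. Suppose that $\mu_0$ and $\mu_1$ have the same moments up to order $D$. For any algorithm that makes at most $L$ queries to the matrix \eqref{eq:hard}, the laws of the output under $\mu_0$ and $\mu_1$ are within total variation distance
\[
n\,(3e^{-L^2}+8\cdot2^{-D}).
\]
\end{theorem}

An algorithm with $L$ queries can apply polynomials of degree $L$ to $H$. Nevertheless, when $L\ge\log n$, matching $O(\log n)$ moments is enough to defeat it. This leads to our main result.

\begin{theorem}[Optimal approximation factor]\label{thm:main}
For every unitarily invariant norm $N$ and every $K$ with $C\log^4n\le K\le n$,
\[
\frac{c\,\Delta_K(N)}{\log^4n}\le\alpha_K(N)\le C\Delta_K(N)\log^8n,
\qquad
\frac{c\,\Delta^+_K(N)}{\log^8n}\le\alpha^+_K(N)\le C\Delta^+_K(N)\log^{16}n .
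\]
Both lower bounds hold for all $1\le K\le n$. The first holds even if the input is known to be symmetric.
\end{theorem}

The constants do not depend on $N$, so the norm may vary with the dimension.

\section{An Application to Schatten and Ky Fan Norms}

In this section, $\approx$ denotes equality up to a factor $C\log^Cn$, and $C\log^4n\le K\le n$. Propositions~\ref{prop:schatten} and~\ref{prop:kyfan} in the Appendix evaluate the moduli. Together with Theorem~\ref{thm:main}, they give the following rates.

\begin{corollary}\label{cor:rates}
\begin{itemize}
\item[(a)] For the Schatten $p$-norm, $1\le p<\infty$, and $j=\lfloor p/2\rfloor$,
\[
\alpha_K\approx1\vee\Big(\frac{n}{K^{p+1}}\Big)^{\theta_p},\qquad\theta_p=\frac{(p-2j)(2j+2-p)}{2p^2}.
\]
\item[(b)] For the Ky Fan $k$-norm,
\begin{align*}
\alpha_K&\approx\inf_{j=2,4,6,\dots}\max\big\{(k/K^2)^{1-1/j},\,(n/k)^{1/j}\big\}&&\text{if }K^2\le k,\\
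\alpha^+_K&\approx\inf_{j=1,2,3,\dots}\max\big\{(k/K^3)^{1-1/j},\,(n/k)^{1/j}\big\}&&\text{if }K^3\le k.
\end{align*}
For larger $K$, the respective factor is $\approx1$.
\end{itemize}
\end{corollary}

For example, the best factor for the nuclear norm is $\approx1\vee(n^{1/2}/K)$. With polylogarithmically many products, the best factor for the Schatten $3$-norm is $\approx n^{1/18}$. At a fixed accuracy, we obtain two different exponents for the Ky Fan norm.

\begin{corollary}\label{cor:kyfan}
Fix $\alpha>1$ and let $k$ be large. Consider estimating $F_k(A)$ within a factor $\alpha$, with implied constants depending on $\alpha$.
\begin{itemize}
\item[(a)] For general matrices, $O(k^{1/2}\log^4n)$ queries suffice and $\Omega(k^{1/2}/\log^4k)$ are necessary.
\item[(b)] For positive semidefinite matrices, $O(k^{1/3}\log^4n)$ queries suffice. If $n\ge k\log^9k$, then $\Omega(k^{1/3}/\log^6k)$ are necessary.
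\end{itemize}
\end{corollary}

Some condition on $n/k$ is needed in (b), because the trace approximates $F_k$ within a factor $n/k$.

\section{Discussion}

We have expressed the best approximation factor for every unitarily invariant norm through the modulus \eqref{eq:modulus}. One set of queries is nearly optimal for all norms at once. The lower bound rests on Theorem~\ref{thm:hide}, which does not refer to norms and may be useful for other spectral functionals.

We have not optimized the logarithmic factors. Because of them, Theorem~\ref{thm:main} does not separate constant from polylogarithmic approximation factors. It also does not determine the dependence on $\epsilon$ of the cost of $(1+\epsilon)$-approximation.

\appendix
\section{Propositions}

\begin{prop}\label{prop:basic}
For $K'\le K$, we have $\Delta_{K'}\le(K/K')^2\Delta_K$. Moreover,
\[
\Delta_K\le1\vee\frac{\varphi(n)}{K\varphi(K)}\le1\vee\frac n{K^2}.
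\]
\end{prop}

\begin{proof}
Since $\varphi(k)/k$ is nonincreasing, $K\varphi(K)\le(K/K')^2K'\varphi(K')$ and $\varphi(n)\le(n/K)\varphi(K)$. Also, $N(x)\le\varphi(n)$ on $[0,1]^n$.
\end{proof}

\begin{prop}\label{prop:schatten}
For $N=\|\cdot\|_p$, the modulus $\Delta_K$ is within a factor $8$ of $1\vee(n/K^{p+1})^{\theta_p}$.
\end{prop}

\begin{proof}
Let $R=K^{p+1}$ and $j=\lfloor p/2\rfloor$. By Proposition~\ref{prop:basic}, we may assume $R<n$. Take a feasible pair in \eqref{eq:modulus}, and let $W=\|y\|_p+R^{1/p}$ be its denominator. Then
\[
\sum_ix_i^{2j}\le n^{1-2j/p}W^{2j},\qquad\sum_ix_i^{2j+2}\le\sum_iy_i^p\le W^p,
\]
where the first sum is $n$ if $j=0$. H\"older's inequality gives $\|x\|_p\le W(n/W^p)^{\theta_p}\le W(n/R)^{\theta_p}$.

Conversely, let $s=(R/n)^{1/p}$ and $h=s^{(p-2j)/2}\in[s,1]$. Let $y$ have $\lceil R\rceil$ entries equal to one and the others equal to $s$. Let $x$ have $\lfloor Rh^{-2j-2}\rfloor$ entries equal to $h$ and the others zero. This number is at most $n$, because $(p-2j)(j+1)\le p$. For every integer $l\ge1$,
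\[
\sum_ix_i^{2l}\le Rh^{2l-2j-2}\le R\max(1,s^{2l-p})\le\sum_iy_i^{2l}.
\]
The middle inequality uses $h\le1$ if $l>j$ and $h\ge s$ if $l\le j$. Finally, $W\le4R^{1/p}$ and $\|x\|_p\ge R^{1/p}(n/R)^{\theta_p}/2$.
\end{proof}

\begin{prop}\label{prop:kyfan}
For $N=F_k$, the moduli $\Delta_K$ and $\Delta_K^+$ are within a factor $3$ of the respective infima in Corollary~\ref{cor:rates}(b). They equal one if $K^2\ge k$ and $K^3\ge k$, respectively.
\end{prop}

\begin{proof}
For $\Delta_K$, let $R=K^2$ and let $j$ range over the positive even integers. For $\Delta_K^+$, let $R=K^3$ and let $j$ range over all positive integers. If $R\ge k$, the denominator is at least $k\ge F_k(x)$. Suppose that $R\le k$, and denote the infimum by $\Psi\ge1$.

For a feasible pair, let $s=\{F_k(y)+R\}/k\ge R/k$. All but $k$ entries of $y$ are at most $s$, so $\sum_iy_i^j\le ks+ns^j$. By H\"older's inequality,
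\[
\frac{F_k(x)}{ks}\le\frac1s\Big(\frac1k\sum_ix_i^j\Big)^{1/j}\le(s^{1-j}+n/k)^{1/j}.
\]
Hence the modulus is at most $2\Psi$.

Conversely, let $s=R/k$. Let $y$ have $R$ entries equal to one and the others equal to $s$, and let $x$ have $k$ entries equal to $s\Psi$. Letting $j\to\infty$ shows that $s\Psi\le1$. Moreover, $k(s\Psi)^j\le\max(R,ns^j)\le\sum_iy_i^j$. The pair is therefore feasible, with numerator $R\Psi$ and denominator at most $3R$.
\end{proof}

\section{Proof of Theorems \ref{thm:upper}--\ref{thm:main}}

The proofs use four lemmas, which are proved in Appendix~\ref{app:lemmas}.

\begin{lemma}\label{lem:ridge}
Suppose that $g\ge\gamma$ and that $\Pi S\Pi$ has been computed. For every $u\ge\tau$, there is a symmetric $X_u\preceq I$ satisfying \eqref{eq:Xu} that can be applied to a vector with $O\{K\epsilon^{-1}\log(n/\epsilon)\}$ products with $S$.
\end{lemma}

\begin{lemma}\label{lem:nuclear}
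A Cauchy matrix of order $r\ge10^5$ satisfies $\|M\|_*\le200r\log r$ with probability at least $0.98$.
\end{lemma}

\begin{lemma}\label{lem:moments}
Let $(x,y)$ be feasible in \eqref{eq:modulus} with $y\ne0$, and let $I_0$ be uniform on $\{1,\dots,n\}$. There are probability measures $\mu_0,\mu_1$ on $[-1,1]$ with equal moments up to order $2q$ and the following properties. A draw $b$ from $\mu_0$ can be coupled with $I_0$ so that $|b|\le y_{I_0}$. Under $\mu_1$, the law of $|b|$ is a mixture that gives weight at least $2/3$ to the law of $x_{I_0}/(4q)$.
\end{lemma}

\begin{lemma}\label{lem:one}
In the setting of Theorem~\ref{thm:hide} with $n=r+1$, the total variation distance is at most $3e^{-L^2}+8\cdot2^{-D}$.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:upper}}

\begin{proof}
Write $\ell=\log(n/\epsilon)$. There are $O(\ell/\epsilon)$ grid points. Each requires $O(\ell/\epsilon^2)$ products with a polynomial in $X_u$ of degree $O(\ell/\epsilon^2)$. By Lemma~\ref{lem:ridge}, the total cost is $O(K\epsilon^{-6}\ell^4)$, which dominates the other steps.

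Work on the event that Lemma~\ref{lem:known}(a) and all trace estimates succeed. Then $\gamma\le15\sigma_{K+1}$. Since $\sigma_K\varphi(K)\le N(A)$ and $\sigma_1\varphi(K)/n\le N(A)$,
\begin{equation}\label{eq:tau}
\tau K\varphi(K)=\epsilon g\varphi(K)\le30\epsilon N(A).
\end{equation}

The ratio $\sigma_i^2/(\sigma_i^2+u^2)$ is at least $1/2+\epsilon/4$ when $\sigma_i\ge(1+\epsilon)u$, and at most $1/2-\epsilon/4$ when $\sigma_i\le u/(1+\epsilon)$. By \eqref{eq:Xu} and Weyl's inequality, for $\tau\le u<\bar u$,
\[
(1-\epsilon)^2m\{(1+\epsilon)u\}\le\hat m(u)\le(1+\epsilon)\big[m\{u/(1+\epsilon)^2\}+\epsilon\big].
\]
Integrate as in \eqref{eq:layer}, using $\sigma_1\le\bar u\le2(1+\epsilon)\sigma_1$. For every $k$, this gives
\[
(1-\epsilon)^3F_k\{(\sigma-2\tau)_+\}\le\hat F_k\le(1+6\epsilon)F_k(\sigma).
\]
By Fan dominance,
\begin{equation}\label{eq:hist}
(1-\epsilon)^3N\{(\sigma-2\tau)_+\}\le N(\hat s)\le(1+6\epsilon)N(A).
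\end{equation}
Since $N\{(\sigma-2\tau)_+\}\ge N(A)-2\tau\varphi(n)$, part (b) follows from \eqref{eq:tau}.

For part (a), let $y\in[0,1]^n$ list the square roots of the eigenvalues of $X_\tau$ in decreasing order. By \eqref{eq:Xu},
\[
\min(\sigma_i,\tau)/\sqrt2\le\tau y_i\le\sigma_i+\tau/n .
\]
Thus $\sigma\le(\sigma-2\tau)_++3\tau y$. As $y$ is feasible in \eqref{eq:That}, it follows from \eqref{eq:hist} that $N(A)\le\hat N$.

Now let $x$ be feasible in \eqref{eq:That}. Then $\|x\|_{2j}\le2\|y\|_{2j}$ for $j\le q$. For $j>q$,
\[
\|x\|_{2j}\le\|x\|_{2q}\le2n^{1/(2q)}\|y\|_\infty\le3\|y\|_{2j}.
\]
Hence $(x/3,y)$ is feasible in \eqref{eq:modulus}, and $\hat T\le3\Delta_K\{N(y)+K\varphi(K)\}$. Also, $\tau N(y)\le N(A)+\tau K\varphi(K)$. By \eqref{eq:tau}, $\tau\hat T\le21\Delta_KN(A)$. Together with \eqref{eq:hist}, this proves (a).
\end{proof}

\subsection{Proof of Theorem \ref{thm:hide}}

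\begin{proof}
Change the laws of $b_1,\dots,b_{n-r}$ from $\mu_0$ to $\mu_1$ one at a time. When the law of $b_i$ is changed, condition on the other $b_j$ and on the corresponding columns of $U$. The orthogonal complement of those columns has dimension $r+1$. On it, $H$ has the law \eqref{eq:hard} with the single diagonal entry $b_i$. Each query to $H$ can be answered with one query to this restriction. Lemma~\ref{lem:one} bounds the effect of each change, and the triangle inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
For the upper bound on $\alpha_K$, apply Theorem~\ref{thm:upper}(a) with $\epsilon=1/10$ and with $\lfloor cK/\log^4n\rfloor$ in place of $K$, and then use Proposition~\ref{prop:basic}.

We turn to the lower bound. Since $\alpha_1\ge\alpha_2$ and $\Delta_1\le4\Delta_2$, we may assume $K\ge2$. Since $\alpha_K\ge1$, we may also assume $\Delta_K\ge C_1\log^4n$ for a large constant $C_1$. Proposition~\ref{prop:basic} then gives $K^2\le n/(C_1\log^4n)$. Choose a feasible pair $(x,y)$ with
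\begin{equation}\label{eq:pair}
N(x)\ge\Delta_KW/2,\qquad W=N(y)+K\varphi(K),
\end{equation}
and let $\mu_0,\mu_1$ be given by Lemma~\ref{lem:moments}.

Let $L$ be an even integer of order $K\log n$, with a sufficiently large constant. Then $r=10^5L^2\le n/2$. Draw $H$ from \eqref{eq:hard}, apply Lemma~\ref{lem:known}(a) to $H^2$, and set
\[
A=(I-\Pi)H(I-\Pi).
\]
Computing $\Pi$ and answering $K$ queries to $A$ takes at most $L$ queries to $H$. By Theorem~\ref{thm:hide} with $D=2q$, the output laws of any $K$-query algorithm on $A$ under $\mu_0$ and $\mu_1$ are within distance $0.1$. It remains to separate the values of $N(A)$.

Under $\mu_0$, we have $|b_i|\le y_{I_i}$ for independent uniform indices $I_i$. The probability that some index occurs at least $\lceil\log n\rceil$ times is at most $n/\lceil\log n\rceil!=o(1)$. Otherwise, $N(b)\le N(y)\log n$. When Lemma~\ref{lem:known}(a) succeeds,
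\[
\sigma_i(A)\le\min\{\sigma_i(H),15\sigma_{K+1}(H)\},\qquad\sigma_{K+1}(H)\le(K+\|M\|_*)/K .
\]
Let $Z=15(K+\|M\|_*)$. The singular values of $M$, truncated at $Z/K$, have sum at most $Z$. By Fan dominance, their norm is at most $Z\varphi(K)/K$. Lemma~\ref{lem:nuclear} gives $Z\le CK^2\log^3n$. Consequently, with probability at least $0.95$,
\begin{equation}\label{eq:null}
N(A)\le N(b)+Z\varphi(K)/K\le C_2W\log^3n .
\end{equation}

Under $\mu_1$, call an index $i$ selected if some $b_j$ is drawn from the mixture component $x_{I_0}/(4q)$ with $I_0=i$. Each index is selected with probability at least $1-e^{-1/3}\ge1/4$, and these events are pairwise negatively correlated. By duality, there is $w\ge0$ with $w^\top x=N(x)$ and $w^\top x'\le N(x')$ for all $x'$. In particular, $w_i\le\varphi(1)$. The sum of $w_ix_i$ over the selected indices is at most $4qN(b)$. It has mean at least $N(x)/4$ and variance at most $\varphi(1)N(x)$. By Chebyshev's inequality and \eqref{eq:pair}, $N(b)\ge N(x)/(32q)$ with probability at least $0.99$.

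Since $A-H$ has rank at most $4K$, we have $\sigma_i(A)\ge\sigma_{i+4K}(H)$. As $|b_i|\le1$, on the same event
\begin{equation}\label{eq:alt}
N(A)\ge N(b)-4\varphi(K)\ge\frac{N(x)}{64q}\ge\frac{\Delta_KW}{128q}.
\end{equation}

Suppose that an algorithm has factor $\alpha<\Delta_K/(128C_2q\log^3n)$. By \eqref{eq:null} and \eqref{eq:alt}, the event $\hat N>\alpha C_2W\log^3n$ has probability at most $1/3+0.05$ under $\mu_0$ and at least $2/3-0.01$ under $\mu_1$. This contradicts the bound $0.1$, and proves the lower bound on $\alpha_K$.

Finally, consider positive semidefinite inputs. The function $Q(x)=N(x_1^2,\dots,x_n^2)^{1/2}$ is a symmetric norm, and $Q(A)^2=N(A^\top A)$. Squaring the coordinates in \eqref{eq:modulus} shows that
\[
\Delta_K^+(N)/2\le\Delta_K(Q)^2\le\Delta_K^+(N).
\]
A product with $A^\top A$ costs two queries to $A$, so $\alpha_K^+(N)\ge\alpha_{2K}(Q)^2$. With Proposition~\ref{prop:basic}, this gives the lower bound for $2K\le n$; for larger $K$ we have $\Delta_K(Q)=1$. For the upper bound, the procedure of Section~\ref{sec:proc} uses only products with $S$. Given a positive semidefinite $S$, run it for the norm $Q$ and $A=S^{1/2}$, and square the output.
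\end{proof}

\subsection{Proof of Corollary \ref{cor:kyfan}}

\begin{proof}
For the upper bounds, apply Theorem~\ref{thm:upper}(b) with a small constant $\epsilon$. In (a), take $N=F_k$ and $K=\lceil k^{1/2}\rceil$. In (b), take the associated norm $Q$, for which $\varphi(j)=\min(j,k)^{1/2}$, and $K=\lceil k^{1/3}\rceil$.

For the lower bounds, padding with zeros reduces the problem to dimension $k$ in (a) and $\lceil k\log^9k\rceil$ in (b). Proposition~\ref{prop:kyfan} then gives $\Delta_K\ge ck^{1/2}/K$ and $\Delta_K^+\ge c\min\{\log^9k,(k/K^3)^{1/2}\}$, respectively. The claims follow from Theorem~\ref{thm:main}.
\end{proof}

\section{Proof of Lemmas \ref{lem:ridge}--\ref{lem:one}}\label{app:lemmas}

\subsection{Proof of Lemmas \ref{lem:ridge}--\ref{lem:moments}}

\begin{proof}[Proof of Lemma \ref{lem:ridge}]
Let $P=\Pi S\Pi+(g^2+u^2)I$, a known matrix. Since $|Av|$ and $|A\Pi v|$ differ by at most $g|v|$,
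\[
S+u^2I\preceq2P,\qquad P\preceq(2+3g^2/u^2)(S+u^2I).
\]
Thus the spectrum of $W=P^{-1/2}(S+u^2I)P^{-1/2}$ lies in a known interval whose endpoints have ratio at most $10K^2/\epsilon^2$. Let $\delta=\epsilon/n^2$. Chebyshev approximation gives a polynomial $p$ of degree $O\{K\epsilon^{-1}\log(1/\delta)\}$ with $1-\delta\le xp(x)\le1$ on this interval. The matrix $R=P^{-1/2}p(W)P^{-1/2}$ then satisfies
\[
(1-\delta)(S+u^2I)^{-1}\preceq R\preceq(S+u^2I)^{-1}.
\]
Take $X_u=I-u^2R$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nuclear}]
The unordered eigenvalues have density proportional to
\[
\prod_{i<j}|\lambda_i-\lambda_j|\prod_i(1+\lambda_i^2)^{-(r+1)/2}.
\]
The substitution $\lambda_i=\tan(\vartheta_i/2)$ turns this into a multiple of $\prod_{i<j}|e^{\ii\vartheta_i}-e^{\ii\vartheta_j}|$ on the torus. The latter is integrable and rotation invariant, so each $\lambda_i$ is standard Cauchy. Hence $\Pr(\|M\|_{\op}>100r)\le0.01$, and
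\[
\E\sum_i\min(|\lambda_i|,100r)\le r\{1+(2/\pi)\log(100r)\}\le2r\log r .
\]
Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:moments}]
Let $p$ be an even polynomial of degree at most $2q$ with $|p|\le1$ on $[0,1]$. Bernstein's bound on ellipses with foci $\pm1$ gives
\[
|p(z)|\le\big(|z|+\sqrt{1+|z|^2}\big)^{2q}\le e^{2q|z|},\qquad z\in\mathbb C.
\]
By Cauchy's estimate at radius $1/(2q)$, the coefficient of $z^{2j}$ has modulus at most $e(2q)^{2j}$. The Hahn--Banach and Riesz theorems therefore give signed measures $\omega_1,\dots,\omega_q$ on $[0,1]$ such that $\omega_j$ has total variation at most $e(2q)^{2j}$ and $\int u^{2l}d\omega_j=1\{l=j\}$ for $0\le l\le q$. Put
\[
\omega=\sum_{j=1}^q(4q)^{-2j}\,\frac{\sum_ix_i^{2j}}{\sum_iy_i^{2j}}\,\omega_j .
\]
This measure has mass zero and total variation at most $e/3$. Its positive and negative parts $\omega^\pm$ thus have the same mass, which is less than $1/2$.

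Let $\pi$ be the law of $x_{I_0}/(4q)$. Let $\pi^\pm$ be the image of the product of $\omega^\pm$ and the law of $I_0$ under $(u,i)\mapsto uy_i$. By construction, $\delta_0+\pi^+$ and $\pi+\pi^-$ have equal even moments of orders $0,\dots,2q$. Their common mass is at most $3/2$. Normalize them and attach an independent random sign to obtain $\mu_0$ and $\mu_1$.
\end{proof}

\subsection{The Likelihood of an Adaptive Transcript}

Consider an algorithm that queries a symmetric $d\times d$ matrix $H$. By conditioning on its random seed and using linearity, we may assume that it is deterministic and makes exactly $L$ orthonormal queries $v_1,\dots,v_L$. After $t$ queries, write
\[
V=(v_1,\dots,v_t),\qquad Y=HV,\qquad B=V^\top Y,\qquad\Gamma=I+Y^\top Y.
\]
We add a subscript $t$ when necessary. The matrix $B$ is symmetric, and $B^2\preceq Y^\top Y$.

Let $V_\perp$ be an orthonormal basis of the orthogonal complement of $V$, chosen as a function of the past and beginning with the next query, if there is one. Let $H'=V_\perp^\top HV_\perp$. The new information in the next answer is the first column $z_{t+1}$ of $H'$. We call $z=(z_1,\dots,z_t)$ the transcript; it determines $V$ and $Y$. Lebesgue measure on symmetric matrices is invariant under orthogonal conjugation. Applying this fact and Fubini's theorem at each step gives $dH=dz\,dH'$, even though the queries are adaptive.

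\begin{lemma}\label{lem:integral}
Let $w=(d-t+1)/2$ and $\rho\ge w$. For fixed $V$ and $Y$,
\[
\int\det(I+H^2)^{-\rho}\,dH'=c_{d-t,\rho}\,\det(I+B^2)^{\rho-w}\det(\Gamma)^{w-2\rho}.
\]
\end{lemma}

\begin{proof}
Let $E=V_\perp^\top Y$. By the Schur complement formula,
\[
\det(I+H^2)=\det(I+B^2)\,|\det(H'-Z)|^2,\qquad Z=\ii I+E(B-\ii I)^{-1}E^\top .
\]
The imaginary part of $Z$ is $T=I+E(I+B^2)^{-1}E^\top$, and $\det T=\det\Gamma/\det(I+B^2)$. Substitute $H'=\operatorname{Re}Z+T^{1/2}XT^{1/2}$. The Jacobian is $(\det T)^w$, and $|\det(H'-Z)|^2=(\det T)^2\det(I+X^2)$. The remaining integral is finite by the proof of Lemma~\ref{lem:nuclear}.
\end{proof}

From now on, let $\rho=(r+1)/2$, $\nu_t=(r+t+1)/2$ and
\[
f_t(z)=\det(I+B^2)^{t/2}\det(\Gamma)^{-\nu_t}.
\]
Note that $r/2\le\nu_t\le r$.

\begin{lemma}\label{lem:mask}
Suppose that the queried matrix is a Cauchy matrix $M$ of order $r>L$. After $L$ queries, with probability at least $1-2e^{-L^2}$, both $\tr\Gamma^{-1}$ and $|\tr(\Gamma^{-1}B)|$ are at most $12L^2/r$.
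\end{lemma}

\begin{proof}
Run the same algorithm on $xI+sM$, where $s>0$. By Lemma~\ref{lem:integral} and rescaling, the transcript has density
\[
c_{r,L}\,s^{L(L+1)/2}\det\{s^2I+(B-xI)^2\}^{L/2}\det\{s^2I+(Y-xV)^\top(Y-xV)\}^{-\nu_L}.
\]
Consider the likelihood ratio of $(x,s)=(\pm1/2,1/2)$ to $(0,1)$. We have $1/4+(\lambda\mp1/2)^2\ge(1+\lambda^2)/6$ for all real $\lambda$. The matrix in the last determinant is $\Gamma\mp B-I/2$. Since $\det(I-X)\le e^{-\tr X}$ for symmetric $X\prec I$, the ratio is at least
\[
\exp\big[-2L^2+\nu_L\{\pm\tr(\Gamma^{-1}B)+\tfrac12\tr\Gamma^{-1}\}\big].
\]
The ratio has mean one under $M$. By Markov's inequality for both signs,
\[
|\tr(\Gamma^{-1}B)|+\tfrac12\tr\Gamma^{-1}\le3L^2/\nu_L
\]
with probability at least $1-2e^{-L^2}$.
\end{proof}

Next, fix $b\in[-1,1]$, and let $r=10^5L^2$ and $d=r+1$. Let $P_b$ denote the following model: $u$ is uniform on the unit sphere, $Hu=bu$, and $H$ restricted to $u^\perp$ is a Cauchy matrix $M$. This is \eqref{eq:hard} with one diagonal entry equal to $b$.

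For a smooth map $F$ with surjective derivative on its zero set, $\delta\{F(x)\}dx$ denotes surface measure on that set divided by $\det(DF\,DF^\top)^{1/2}$. By the coarea formula, it may be computed by solving $F=0$ for any group of variables with nonzero Jacobian. In particular, if $R$ has full column rank, then $\delta(R^\top u)du$ is a multiple of the uniform measure on the unit sphere of $\ker R^\top$.

\begin{lemma}\label{lem:joint}
Under $P_b$ and after $t\le L$ queries, $R=Y-bV$ has full column rank almost surely. The joint law of $(z,u)$ is
\[
c_{r,t}\,f_t(z)\,\Phi_b(V^\top u)\,\delta(R^\top u)\,du\,dz,
\]
where $c_{r,t}$ does not depend on $b$, and
\[
\Phi_b(a)=\big|1-(b-\ii)a^\top(B-\ii I)^{-1}a\big|^{t}\,\big\{1-(1+b^2)a^\top\Gamma^{-1}a\big\}^{-\nu_t}.
\]
\end{lemma}

\begin{proof}
We first show by induction that, up to a constant independent of $b$, the law of $(z,u,H')$ is
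\begin{equation}\label{eq:induct}
(1+b^2)^\rho\det(I+H^2)^{-\rho}\;\delta\{V_\perp^\top(H-bI)u\}\,dH'\;\delta(R^\top u)\,du\;dz .
\end{equation}
For $t=0$, this is the definition of $P_b$. Suppose that it holds at time $t<L$, and fix $z$, so that the next query $v$ is fixed. The space $\ker R^\top$ has dimension $r+1-t>t+2$, so $u\notin\operatorname{span}(V,v)$ almost surely.

Split $H'$ into its first column $z_{t+1}$ and the remaining block. The first delta factor in \eqref{eq:induct} splits into $\delta\{u^\top(Hv-bv)\}$ and the corresponding factor for the remaining block. The constraint $u^\top(Hv-bv)=0$ is smooth in $(u,z_{t+1})$ and involves no other free variable. Its gradient in $z_{t+1}$ is $V_\perp^\top u$. Its gradient along the sphere of $\ker R^\top$ vanishes only if $Hv-bv$ lies in the range of $R$.

The last condition confines $z_{t+1}$ to an affine space of dimension at most $t$. This is null both in $\R^{r+1-t}$ and in any hyperplane of it. Likewise, $\operatorname{span}(V,v)$ remains null in the sphere after one more linear constraint. Thus both gradients are nonzero almost everywhere in either order of integration, and the coarea formula lets us exchange the integrations in $u$ and $z_{t+1}$. Rotating the remaining block to the next basis proves \eqref{eq:induct} and the rank assertion at time $t+1$.

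We now integrate out $H'$. Write $u=Va+sv_*$, where $v_*\perp V$ is a unit vector and $s=(1-|a|^2)^{1/2}>0$. The delta factor fixes the column of $H'$ in the direction $v_*$, with factor $s^{-(r+1-t)}$. The remaining integral is given by Lemma~\ref{lem:integral} for the $t+1$ columns $(V,v_*)$. It is a constant times $\det(I+\tilde B^2)^{t/2}\det(\tilde\Gamma)^{-\nu_t}$, where tildes refer to these columns. Changing basis to $(V,u)$ and using $Hu=bu$, we find
\begin{align*}
\det(\tilde B-\ii I)&=s^{-2}(b-\ii)\det\{B-\ii I-(b-\ii)aa^\top\},\\
\det\tilde\Gamma&=s^{-2}(1+b^2)\det\{\Gamma-(1+b^2)aa^\top\}.
\end{align*}
The total power of $s$ is $-2t+2\nu_t-(r+1-t)=0$, and that of $1+b^2$ is $\rho+t/2-\nu_t=0$. The rank-one determinant formula gives the result.
\end{proof}

\subsection{Proof of Lemma \ref{lem:one}}

\begin{proof}
We use the following bound. If $\zeta$ is uniform on the unit sphere of a $d'$-dimensional subspace and $0\preceq W\preceq(d'/4)I$, then
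\begin{equation}\label{eq:sphere}
\E\exp(\zeta^\top W\zeta)\le\exp(2\tr W/d').
\end{equation}
Indeed, by Jensen's inequality the left side increases if $\zeta$ is replaced by a Gaussian vector with covariance $I/d'$ on that subspace. The Gaussian expectation is $\det(I-2W_0/d')^{-1/2}$, where $W_0$ is the compression of $W$.

Let $\eta=48L^2/r<1/2000$, and define the set of transcripts
\[
\mathcal G=\{\tr\Gamma_L^{-1}\le\eta/2,\ |\tr(\Gamma_L^{-1}B_L)|\le\eta\}.
\]

\emph{Step 1: $P_b(\mathcal G^c)\le3e^{-L^2}$ for every $b\in[-1,1]$.}
Given $u$, the algorithm amounts to querying $M$ at the columns of $V_0=(I-uu^\top)V$. With $a=V^\top u$, we have $V_0^\top V_0=I-aa^\top$ and
\[
\Gamma_0:=V_0^\top(I+M^2)V_0=\Gamma-(1+b^2)aa^\top,\qquad B_0:=V_0^\top MV_0=B-baa^\top .
\]
Apply Lemma~\ref{lem:mask} after orthonormalizing these columns in order. On an event $\mathcal E$ of probability at least $1-2e^{-L^2}$, at time $L$,
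\[
\tr\{\Gamma_0^{-1}(I-aa^\top)\}\le\eta/4,\qquad|\tr(\Gamma_0^{-1}B_0)|\le\eta/4 .
\]
The first bound also holds at earlier times, because passing to a principal submatrix cannot increase the trace of the inverse. Therefore, on $\mathcal E$,
\begin{equation}\label{eq:prefix}
|V_t^\top u|^2\le1/2\quad\Longrightarrow\quad\tr\Gamma^{-1}\le\tr\Gamma_0^{-1}\le\eta/2\ \text{ at time }t.
\end{equation}
Moreover, the resolvent identity gives
\[
\tr(\Gamma^{-1}B)=\tr(\Gamma_0^{-1}B_0)+b\,a^\top\Gamma_0^{-1}a-(1+b^2)a^\top\Gamma^{-1}B\Gamma_0^{-1}a .
\]
Suppose that $\mathcal E$ holds and $|V_L^\top u|^2\le1/2$. Since $\|\Gamma^{-1}B\|_{\op}\le1$, the three terms have moduli at most $\eta/4$, $\eta/4$ and $\eta/2$. Hence the transcript lies in $\mathcal G$.

It remains to consider the first time $t$ at which $|V_t^\top u|^2>1/2$. On $\mathcal E$, \eqref{eq:prefix} shows that $\tr\Gamma_{t-1}^{-1}\le\eta/2$. Condition on a transcript of length $t-1$ with this property; it determines $V_t$. By Lemma~\ref{lem:joint}, $u$ has density proportional to $\Phi_b(V_{t-1}^\top u)$ on the unit sphere of a subspace of dimension $d'\ge r/2$. This function is at most $3^Le^{2\eta r}$ everywhere, and at least $4^{-L}$ where $|V_t^\top u|^2\le1/2$.

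Under the uniform law, \eqref{eq:sphere} with $W=(d'/4)V_tV_t^\top$ bounds the probability of $|V_t^\top u|^2>1/2$ by $e^{L/2-r/16}$. Its conditional probability is therefore at most
\[
2\cdot12^L\,e^{2\eta r+L/2-r/16}\le e^{-r/32}.
\]
Summing over $t$ gives $P_b(\mathcal G^c)\le2e^{-L^2}+Le^{-r/32}\le3e^{-L^2}$.

\emph{Step 2: the likelihood on $\mathcal G$.}
Fix $z\in\mathcal G$, and let
\[
G=Y^\top Y,\qquad J=G^{-1/2}BG^{-1/2},\qquad d'=r+1-L .
\]
Since $G=\Gamma-I\succeq\Gamma/2$ and $B^2\preceq G$,
\begin{equation}\label{eq:J}
\tr G^{-1}\le\eta,\qquad\|J\|_F^2\le\eta,\qquad|\tr J|\le2\eta .
\end{equation}
The last bound uses $G^{-1}-\Gamma^{-1}=\Gamma^{-1}G^{-1}$ and $\|G^{-1}B\|_{\op}\le1$. For a unit vector $\zeta\in\ker Y^\top$, put
\[
\beta=V^\top\zeta,\qquad\xi=\zeta+bY(G-bB)^{-1}\beta,\qquad\kappa=\xi^\top\xi .
\]

Write a point of $\R^{r+1}$ as $\zeta+Yx$ with $\zeta\in\ker Y^\top$. The constraint in Lemma~\ref{lem:joint} becomes $(G-bB)x=bV^\top\zeta$. Thus, for $b\in[-1,1]$, the delta measure on $\ker(Y-bV)^\top$ is the image of $(\det G)^{-1/2}\det(I-bJ)^{-1}d\zeta$ under the linear map $\zeta\mapsto\xi$. Passing to unit spheres contributes the factor $\kappa^{-d'/2}$. The density of the transcript under $P_b$ is therefore $w(z)\Lambda_z(b)$, where $w\ge0$ does not depend on $b$, and
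\begin{equation}\label{eq:Lambda}
\Lambda_z(b)=\det(I-bJ)^{-1}\,\E\big\{\kappa^{-d'/2}\,\Phi_b(\kappa^{-1/2}V^\top\xi)\big\}.
\end{equation}
Here $\zeta$ is uniform on the unit sphere of $\ker Y^\top$. At $b=0$,
\[
\Lambda_z(0)\ge\E(1-|\beta|^2)^L\ge1-L^2/d'\ge1/2 .
\]
It follows that $\int_{\mathcal G}w(z)\,dz\le2$.

\emph{Step 3: holomorphic extension.}
Let $b$ be complex with $|b|\le2$. Write $a=V^\top\xi$ and $h=\beta^\top G^{-1}\beta\le\eta|\beta|^2$. By \eqref{eq:J}, $\|(I-bJ)^{-1}\|_{\op}\le2$. We have
\begin{gather*}
\kappa=1+b^2\beta^\top G^{-1/2}(I-bJ)^{-2}G^{-1/2}\beta,\\
a=\beta+bB(G-bB)^{-1}\beta,\qquad G^{-1/2}a=(I-bJ)^{-1}G^{-1/2}\beta .
\end{gather*}
Consequently,
\[
|\kappa-1|\le16h,\qquad|a|\le2|\beta|,\qquad|a^\top\Gamma^{-1}a|\le4h .
\]
For real $b$, the integrand in \eqref{eq:Lambda} equals
\[
\kappa^{-d'/2}\Big\{1-\frac{(1+b^2)a^\top\Gamma^{-1}a}{\kappa}\Big\}^{-\nu_L}\prod_{\pm}\Big\{1-\frac{(b\pm\ii)a^\top(B\pm\ii I)^{-1}a}{\kappa}\Big\}^{L/2}.
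\]
The first two bases are within $16h$ and $40h$ of one, and $L/2$ is an integer. This expression is therefore holomorphic on $|b|\le2$. Each base in the product has modulus at most $1+24|\beta|^2$. Using $|1+x|^{-1}\le e^{2|x|}$ for $|x|\le1/2$, the expression is bounded in modulus by
\[
\exp(96rh+24L|\beta|^2)=\exp(\zeta^\top W\zeta),\qquad W=V(96rG^{-1}+24LI)V^\top .
\]
Here $\tr W\le96r\eta+24L^2\le r/20$ and $d'\ge r/2$, so \eqref{eq:sphere} bounds the expectation by $e^{1/5}$. By \eqref{eq:J} and the power series for $\log\det$,
\[
|\det(I-bJ)|^{-1}\le\exp(|b||\tr J|+|b|^2\|J\|_F^2)\le e^{8\eta}.
\]
Thus $\Lambda_z$ is holomorphic, with $|\Lambda_z|\le2$, on $|b|\le2$.

\emph{Step 4: moment matching.}
By Cauchy's estimate, the $j$th Taylor coefficient of $\Lambda_z$ has modulus at most $2\cdot2^{-j}$. The measures $\mu_0$ and $\mu_1$ are supported on $[-1,1]$ and have equal moments up to order $D$. Hence
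\[
\Big|\int\Lambda_z\,d(\mu_0-\mu_1)\Big|\le\sum_{j>D}4\cdot2^{-j}=4\cdot2^{-D}.
\]
By Step 2, the two mixtures differ by at most $8\cdot2^{-D}$ on any subset of $\mathcal G$. By Step 1, each gives $\mathcal G^c$ probability at most $3e^{-L^2}$. This proves the lemma.
\end{proof}

\end{document}
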